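\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}\newcommand{\DD}{\mathcal D}\newcommand{\QQ}{\mathcal Q}
\newcommand{\SLZ}{\mathrm{SL}_2\Z}\newcommand{\GL}{\mathrm{GL}_2^+\R}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Teichm\"uller curves in genus two: The principal stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generic holomorphic quadratic differential in genus two has four simple zeroes. We classify all but finitely many of the Teichm\"uller curves in $\M_2$ generated by such differentials. Apart from those obtained from McMullen's Weierstrass curves by a double cover construction, each is determined by its degree $N$ and by a type, which records the positions of Weierstrass points. For every large $N$ there are exactly seven such curves when $N$ is odd, and exactly six when $N$ is even.

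Equivalently, we determine the $\SLZ$ orbits of large square-tiled surfaces in the hyperelliptic locus of $\Omega\M_3^{\rm odd}(2,2)$, an orbit closure of rank three. The proof cuts these surfaces into two tori and two cylinders. An auxiliary polynomial on a Grassmannian shows that some such splitting has nearly coprime parameters, and Dehn twists of splittings then connect all surfaces of one type.
\end{abstract}

\tableofcontents

\section{Introduction}

Every Teichm\"uller curve in the moduli space $\M_2$ is generated by a holomorphic quadratic differential $q$. The classification theorems of McMullen \cite{McM05,McM06}, and the parity conjecture studied by Duryev \cite{Dur}, concern the case where $q$ is the square of a 1-form. A generic $q$ is not a square: it has four simple zeroes. These differentials form the {\em principal stratum} $\QQ(1,1,1,1)$. In this paper we classify the Teichm\"uller curves that they generate, with finitely many exceptions.

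We state the result first for square-tiled surfaces and then for Teichm\"uller curves. A sketch of the proof and a review of earlier work follow.

\head{The hyperelliptic locus.}
A point of $\QQ(1,1,1,1)$ is a curve $y^2=f(x)$ with a differential $q=p(x)\,dx^2/f(x)$. Here $f$ and $p$ have degrees $6$ and $2$, and $fp$ has distinct roots. We associate to it the genus three surface
$$X:\ y^2=f(x)p(x),\qquad \omega=p(x)\,dx/y .$$
This identifies $\QQ(1,1,1,1)$, compatibly with the action of $\GL$, with the locus
$$\LL=\{(X,\omega)\in\Omega\M_3(2,2)\mid X \text{ is hyperelliptic and both zeroes are Weierstrass points}\}$$
(see \cite{Vas,HLM12}). Teichm\"uller curves generated by the principal stratum thus correspond bijectively to closed $\GL$ orbits in $\LL$. We write $\DD\subset\LL$ for the set of unramified double covers of surfaces in $\Omega\M_2(2)$. We usually omit $\omega$ from the notation.

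\head{Degree and type.}
Identify $\C$ with $\R^2$. A surface $X\in\LL$ is a {\em primitive square-tiled surface of degree $N$} if its absolute periods form the lattice $\Z^2$ and its area is $N$. Integrating $\omega$ from a zero gives a map $\pi:X\to E_0=\R^2/\Z^2$ of degree $N$. It sends the eight Weierstrass points to the four 2-torsion points.

The {\em type} of $X$ is the unordered list of the numbers of Weierstrass points in these four fibers, with a star for each zero that the fiber contains. The possible types are (\S\ref{sec:back}):
\begin{equation}\label{eq:types}
\begin{array}{ll}
N \text{ odd:} & (5^{**},1,1,1),\ (5^*,1^*,1,1),\ (5,1^*,1^*,1),\\
 & (3^{**},3,1,1),\ (3^*,3^*,1,1),\ (3^*,3,1^*,1),\ (3,3,1^*,1^*);\\[3pt]
N \text{ even:} & (4^{**},2,2,0),\ (4^*,2^*,2,0),\ (4,2^{**},2,0),\ (4,2^*,2^*,0),\\
 & (2^{**},2,2,2),\ (2^*,2^*,2,2).
\end{array}
\end{equation}
Our main result is that there is no further invariant.

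\begin{theorem}\label{main}
There is a constant $N_0$ such that, for every $N\ge N_0$, the primitive square-tiled surfaces of degree $N$ in $\LL\setminus\DD$ form exactly one $\SLZ$ orbit of each type listed in \eqref{eq:types}. In particular there are seven orbits when $N$ is odd and six when $N$ is even.
\end{theorem}

\head{Teichm\"uller curves.}
Let $V_N^\tau\subset\M_2$ be the curve corresponding to the orbit of degree $N$ and type $\tau$. Together with known results on non-arithmetic orbits, Theorem~\ref{main} gives:

\begin{theorem}\label{classification}
With finitely many exceptions, the Teichm\"uller curves in $\M_2$ generated by quadratic differentials with simple zeroes are:
\begin{enumerate}
\item[(1)] the pairwise distinct curves $V_N^\tau$, where $N\ge N_0$ and $\tau$ is as in \eqref{eq:types}; and
\item[(2)] the curves corresponding to the double covers, lying in $\LL$, of Veech surfaces in $\Omega\M_2(2)$.
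\end{enumerate}
\end{theorem}

The Veech surfaces in (2) generate the Weierstrass curves classified in \cite{McM05}. For their double covers see \cite{GP,LF}.

The constant $N_0$ is not effective, because we use the finiteness theorem of \cite{EMM}, and we do not list the exceptional curves. The parity conjecture and the other non-principal strata are not treated here.

\head{Idea of proof.}
Outside $\DD$ and finitely many closed orbits, a surface in $\LL$ splits into two slit tori and two cylinders. To a splitting of a square-tiled surface we attach an integer, the {\em defect}, which is a product of greatest common divisors. It measures the failure of the unipotent subgroup of $\SLZ$ to twist the pieces independently. The proof has three steps.
\begin{enumerate}
\item[I.] Every large surface outside $\DD$ has a splitting of defect at most $N^{\eps}$ (\S\ref{sec:small}). The surface has $K$ splittings in general position, and all their defects are controlled by one polynomial in the periods, of degree $O(\sqrt K)$.
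\item[II.] When the defect is small, the $\SLZ$ orbit contains surfaces on which a Dehn twist transfers area between the pieces (\S\ref{sec:bridge}). Six such moves make the defect bounded (\S\ref{sec:proof}).
\item[III.] Three more moves connect any two of the resulting splittings that have the same degree and type (\S\ref{sec:proof}).
\end{enumerate}

\head{Previous results.}
The $\SLZ$ orbits of square-tiled surfaces were classified in $\Omega\M_2(2)$ by Hubert--Leli\`evre \cite{HL} (prime degree) and McMullen \cite{McM05}, and in the Prym loci with one zero by Lanneau--Nguyen \cite{LN}. Duryev \cite{Dur} proved infinitely many cases of the parity conjecture for $\Omega\M_2(1,1)$; see \cite{JM} for a recent account. All these loci have rank two, whereas $\LL$ has rank three. For the minimal stratum in genus three there is a conjecture of Delecroix and Leli\`evre, recorded in \cite{B+}, of which Theorem~\ref{main} is the analogue for $\LL$. The type is a form of the invariant of Kani \cite{Kani} and Hubert--Leli\`evre \cite{HL}.

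\head{Related research.}
Our splittings are the $2T_{\rm fix}2C$ splittings of Hubert, Lanneau and M\"oller \cite{HLM09,HLM12}, who used them to find dense orbits in $\LL$. Resplitting by a Dehn twist appears there and goes back to McMullen \cite{McM07}. Measuring unipotent orbits by greatest common divisors is standard, and is used in \cite{HL,McM05,Dur}. Step I exploits that a common factor is a condition of codimension two, as in the sieve of Ekedahl \cite{Eke}.

\section{Background and the type invariant}\label{sec:back}

This section collects the results that we quote, and establishes the list of types:

\begin{proposition}\label{prop:types}
The type of a primitive square-tiled surface in $\LL$ is well defined, is $\SLZ$ invariant, and appears in \eqref{eq:types}.
\end{proposition}

\head{Invariant subsets.}
The locus $\LL$ is a connected affine invariant submanifold of $\Omega\M_3^{\rm odd}(2,2)$. The hyperelliptic involution fixes both zeroes, so the six absolute periods are local coordinates on $\LL$. We use the following theorems.
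\begin{enumerate}
\item[(a)] A closed $\GL$ invariant subset of a stratum is a finite union of affine invariant submanifolds \cite[Theorem 2.2]{EMM}.
\item[(b)] The tangent space of such a submanifold projects to a symplectic subspace of $H^1$ \cite{AEM}. Half the dimension of this subspace is the {\em rank}.
\item[(c)] The only four-dimensional affine invariant submanifold of rank two in $\Omega\M_3^{\rm odd}(2,2)$ is the locus of unramified double covers of surfaces in $\Omega\M_2(2)$ \cite{AN}.
\item[(d)] In each stratum, all but finitely many non-arithmetic closed orbits have codimension two in an affine invariant submanifold of rank two \cite[Theorem 1.5]{EFW}.
\item[(e)] The monodromy group of the family of hyperelliptic curves with labeled Weierstrass points is the level two congruence subgroup of $\Sp_{2g}\Z$ \cite{AC}.
\end{enumerate}
By (b), a proper affine invariant submanifold of $\LL$ is a closed orbit, or has dimension four and rank two. So (a) and (c) give:

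\begin{proposition}\label{prop:open}
A nonempty open $\GL$ invariant subset of $\LL$ contains all of $\LL\setminus\DD$ except for finitely many closed orbits.
\end{proposition}

\head{Weierstrass points.}
The hyperelliptic involution covers $z\mapsto -z$. Hence $2\pi$ defines a map from the Weierstrass points to $\Z^2/2\Z^2=\F_2^2$.

\begin{proof}[Proof of Proposition~\ref{prop:types}]
Changing the base zero, or applying $\SLZ$, permutes the four fibers. The involution pairs off the non-Weierstrass points of each fiber, and $\pi$ has local degree $1$ or $3$ at a Weierstrass point. So each of the four numbers is congruent to $N$ modulo $2$, and they add up to $8$.

The group $H_1(X,\Z)$ is generated by lifts of arcs between branch points, and these have periods $2\pi(W)-2\pi(W')$ modulo $2$. By primitivity at least three of the four numbers are nonzero. This leaves $(5,1,1,1)$, $(3,3,1,1)$, $(4,2,2,0)$ and $(2,2,2,2)$. Placing the two stars gives \eqref{eq:types}.
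\end{proof}

\section{Splittings}\label{sec:split}

Here we define splittings and their defect, and describe the two moves used in the proof. The first (Theorem~\ref{rigid}) changes the surface within its $\SLZ$ orbit and keeps the areas of the pieces. The second (Theorem~\ref{resplit}) keeps the surface and changes the areas.

\head{Period maps.}
Let $H=H_0\oplus H_1\oplus H_2$ be a symplectic lattice, where $H_j$ has a basis $a_j,b_j$ with $\langle a_j,b_j\rangle=1$. For $x,y\in\R^2$ put $x\times y=\det(x,y)$. For a homomorphism $P:H\to\R^2$ we write
$$u_j=P(a_j),\quad v_j=P(b_j),\quad s=u_0,\quad A_j=u_j\times v_j,\quad \Lambda_i=P(H_i)\ \ (i=1,2).$$
The $A_j$ are the {\em areas} of $P$, and their sum is its {\em degree}. We call $P$ {\em integral} if $P(H)\subset\Z^2$, and {\em primitive} if $P(H)=\Z^2$. It is a {\em splitting} if all $A_j>0$ and the segment $[0,s]$ contains no nonzero point of $\Lambda_1\cup\Lambda_2$.

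\head{The surface $X(P)$.}
Given a splitting, slit each torus $T_i=\R^2/\Lambda_i$ along $[0,s]$. Let $C$ and $C'$ be two copies of the cylinder made from the parallelogram spanned by $s$ and $v_0/2$, by gluing the sides parallel to $v_0$. Glue $T_1,C,T_2,C'$ cyclically along the sides parallel to $s$. The result is a surface $X(P)$ of area $A_0+A_1+A_2$. The ends of the slit in $T_i$ become a double zero $z_i$.

Rotation by a half turn about the midpoints of the slits extends to an involution exchanging $C$ and $C'$. It fixes $z_1$, $z_2$ and three more points in each torus, so $X(P)\in\LL$. We have $X(gP)=gX(P)$ for $g\in\GL$, and $X(P)$ depends only on $\Lambda_1$, $\Lambda_2$, $s$ and $v_0 \bmod 2s$.

The surface has a {\em standard marking} $H\cong H_1(X(P),\Z)$ with period map $P$. The classes $a_i,b_i$ are curves in $T_i$ avoiding the slit, $a_0$ is the core of $C$, and $b_0$ crosses $C$ and $C'$ once, passing around an end of each slit. In particular the surfaces $X(P)$ fill an open subset of $\LL$. When $P$ is primitive and $\pi(z_1)=0$, the values of $2\pi$ modulo $2$ at the Weierstrass points are
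\begin{equation}\label{eq:W}
z_1:\ 0,\qquad z_2:\ v_0,\qquad T_1:\ s+\{u_1,v_1,u_1+v_1\},\qquad T_2:\ v_0+s+\{u_2,v_2,u_2+v_2\}.
\end{equation}
Conversely, any eight labeled values in $\F_2^2$ with sum zero, the first of them being $0$, come from a unique $P \bmod 2$.

\head{The defect.}
For integral $P$ put $c_i=\gcd(s\times u_i,\,s\times v_i)$ and
$$D(P)=c_1\,c_2\,\gcd(A_0,A_1)\,\gcd(A_0,A_2)\,\gcd(A_1,A_2).$$
A prime $p$ does not divide $D(P)$ if and only if it divides at most one area and $s\times\Lambda_i\not\equiv0 \bmod p$ for $i=1,2$. This holds, for example, when $p$ divides no area. We will often use the following evident fact.
\begin{equation}\label{eq:cong}
\parbox{0.84\textwidth}{If $P'\equiv P \bmod p^e$ and $p^e\nmid D(P)$, then each of the five factors of $D$ has the same $p$-adic valuation for $P'$ as for $P$.}
\end{equation}

The {\em content} of an integer vector is the gcd of its coordinates. Let $P$ be an integral splitting and let $\ell$ be the content of $s$. After applying $\SLZ$ we can write
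\begin{equation}\label{eq:normal}
s=(\ell,0),\qquad v_0=(t_0,h_0),\qquad \Lambda_i=\Z(w_i,0)+\Z(t_i,h_i),\qquad w_i,h_i>0.
\end{equation}
Then $A_0=\ell h_0$, $A_i=w_ih_i$ and $c_i=\ell h_i$. Therefore
\begin{equation}\label{eq:ci}
c_i \ \text{ divides }\ \gcd(A_0,\,s\times u_i)\cdot\gcd(A_i,\,s\times u_i).
\end{equation}

We write $P\sim P'$ when $X(P)$ and $X(P')$ lie in one $\SLZ$ orbit. We also recall an elementary fact: if two primitive vectors of $\Z^2$ are congruent modulo $M$, then some $g\in\SLZ$ with $g\equiv I \bmod M$ takes one to the other.

\begin{theorem}\label{rigid}
Let $P,P'$ be integral splittings with the same areas, and let $M$ be a multiple of $2D(P)^2$. Suppose that $P'\equiv P \bmod M$ and that every prime factor of $D(P')$ divides $M$. Then $P\sim P'$.
\end{theorem}

\begin{proof}
By \eqref{eq:cong} the numbers $c_i$ are the same for $P$ and $P'$. So is $\ell$, by the same argument, since $\ell\mid c_1$. Hence the numbers $h_0,h_i,w_i$ also agree.

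Put $P$ in the form \eqref{eq:normal}, applying the same matrix to $P'$. Let $M'=M/\ell$. After applying to $P'$ a matrix congruent to $I$ modulo $M'$, we have $s'=s$ and $P'\equiv P \bmod M'$.

The lattice $\Lambda_i'$ contains a vector $(t_i,h_i)+M'(\alpha,\beta)$. Its coefficient on $(t_i',h_i)$ is $1+M'\beta/h_i$, so
$$t_i'-t_i\equiv M'\alpha-(M'\beta/h_i)\,t_i' \pmod{w_i}.$$
Thus $t_i'-t_i\equiv k_ih_i \bmod w_i$ for some multiple $k_i$ of $M'/h_i^2$. Since $2c_i^2\gcd(A_1,A_2)$ divides $M$, both $k_i$ are divisible by $2\ell\gcd(w_1,w_2)$. The congruences
$$k\equiv k_1 \bmod w_1,\qquad k\equiv k_2 \bmod w_2,\qquad k\equiv0 \bmod 2\ell$$
are therefore pairwise compatible, and have a solution $k$.

The shear $(x,y)\mapsto(x+ky,y)$ fixes $s$, takes $\Lambda_i$ to $\Lambda'_i$, and fixes $v_0$ modulo $2s$. Finally $v_0'\equiv v_0 \bmod 2s$, because these vectors have the same height and $2\ell\mid M'$.
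\end{proof}

\head{Resplitting.}
Put
$$\gamma=v_0+v_1+v_2,\qquad \delta_j=\gamma\times v_j,\qquad \delta=(\delta_0,\delta_1,\delta_2).$$
Note that $\delta_0+\delta_1+\delta_2=0$. For $k\in\Z$ let $P_k$ be obtained from $P$ by replacing each $u_j$ with $u_j+k\gamma$. This is the composition of $P$ with a symplectic transvection. The areas of $P_k$ are $A_j+k\delta_j$.

\begin{theorem}\label{resplit}
Suppose that $s\times v_i<A_i$ for $i=1,2$, and that
$$s\times v_j>0\quad\text{and}\quad s\times v_j+k\delta_j>0\qquad (j=0,1,2).$$
Then $P$ and $P_k$ are splittings, and $X(P_k)=X(P)$.
\end{theorem}

\begin{proof}
Every $\lambda\in\Lambda_i$ has $\lambda\times v_i\in A_i\Z$. So $0<s\times v_i<A_i$ shows that $P$ is a splitting. The vectors $r_i=u_i-s$ are the same for $P_k$, and $(s+k\gamma)\times v_j=s\times v_j+k\delta_j$. Hence $P_k$ satisfies the same inequalities and is a splitting too.

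The slit torus $T_i$ is the union of the parallelogram spanned by $s$ and $v_i$, whose sides parallel to $s$ form the slit, and a cylinder $Z_i$ with core $v_i$ and crossing vector $r_i$. These two parallelograms, together with those of $C$ and $C'$, form an annulus.

To describe it, let $\Pi\subset\R^2$ be the $\gamma$-periodic broken line with successive edges $v_1,\,v_0/2,\,v_2,\,v_0/2$. All its edges cross the direction of $s$ positively, so the annulus is the strip between $\Pi$ and $\Pi+s$, taken modulo $\gamma$. We recover $X(P)$ by gluing each edge $v_0/2$ of $\Pi$ to its translate by $s$, and inserting $Z_i$ between the edge $v_i$ and its translate by $s$.

The same description holds for $P_k$, with $s+k\gamma$ in place of $s$. Since $\Pi+s+k\gamma=\Pi+s$, the strip is unchanged. Modulo $\gamma$ the gluings are unchanged as well.
\end{proof}

\section{Reference surfaces}\label{sec:ref}

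We now construct a surface of each type, and show that the type accounts for all congruence conditions on the periods.

\head{Admissible markings.}
Fix a splitting $P_\circ$ with areas $(1/5,2/5,2/5)$. A marking of $X\in\LL$ is {\em admissible} if it is obtained by transporting the standard marking of $X(P_\circ)$ along a path in $\LL$. Any two admissible markings of $X$ differ by an element of the monodromy group $\Gamma\subset\Sp(H)$.

The locus $\LL$ fibers over the space of branch configurations with connected fibers. So $\Gamma$ contains the level two congruence subgroup, by (e). Transport also labels the Weierstrass points, and \eqref{eq:W} remains valid for this labeling. Every labeling in which $z_1,z_2$ are the zeroes occurs.

\begin{theorem}\label{reference}
There is a constant $D_0$ with the following property. Let $\tau$ be a type in \eqref{eq:types} and let $N$ be a large integer of the corresponding parity. Then there is a primitive splitting $P^{\tau,N}$ of degree $N$ such that:
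\begin{enumerate}
\item[(i)] $X(P^{\tau,N})$ has type $\tau$ and is not in $\DD$, and $D(P^{\tau,N})\le D_0$;
\item[(ii)] for every even $L$, each $\SLZ$ orbit of degree $N$ and type $\tau$ contains a surface with an admissible marking whose period map is congruent to $P^{\tau,N}$ modulo $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Represent $\tau$ by eight values in $\F_2^2$, with value $0$ at $z_1$. Their sum is zero, since the four multiplicities have the same parity. Among the six points other than $z_1,z_2$, some three have nonzero sum. Otherwise all six values would vanish, contradicting that three fibers are nonempty. Assign these three points to $T_1$. After a linear change of $\F_2^2$, \eqref{eq:W} then defines a surjection $H\to\F_2^2$ with $s=(1,0)$.

Lift it as follows. Take $s=(1,0)$. Lift $u_i,v_i$ to vectors with first coordinate divisible by $3$ and second coordinate $1$ or $2$, in such a way that $A_1,A_2$ are positive and distinct. These choices depend only on $\tau$. Finally take $v_0=(t_0,N-A_1-A_2)$ with $t_0\in\{0,1\}$, which is a lift for all $N$ of one parity.

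For large $N$ this is a splitting. Its image contains $2\Z^2$, so it is primitive. It has type $\tau$, so by Proposition~\ref{prop:types} the parity of $N$ is the one listed in \eqref{eq:types}. Its defect is bounded, since $c_i\le2$ and $A_1,A_2$ are fixed.

A deck involution over $\Omega\M_2(2)$ would exchange $z_1$ and $z_2$. The torus $T_i$ is the only horizontal cylinder whose boundary contains $z_i$ alone, so the involution would exchange $T_1$ and $T_2$. This is impossible since $A_1\ne A_2$.

(ii) Every permutation of $\F_2^2$ is affine. So after applying $\SLZ$ and choosing the labeling, a surface of type $\tau$ has an admissible marking with period map $P\equiv P^{\tau,N} \bmod 2$.

View the two period maps as pairs $(\alpha,\beta)$ and $(\alpha',\beta')$ in the symplectic lattice $H^*$. Each pair is independent modulo every prime, and $\langle\alpha,\beta\rangle=\langle\alpha',\beta'\rangle=N$. For odd $p$, Witt's theorem gives an element of $\Sp_6\F_p$ taking one pair to the other modulo $p$. For $p=2$ we take the identity.

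Now suppose that $(\alpha',\beta')=(\alpha,\beta)+p^e(x,y)$ with $e\ge1$. Then $\langle x,\beta\rangle\equiv\langle y,\alpha\rangle \bmod p$. Hence there is a symmetric bilinear form modulo $p$, which we write as $\langle Z\,\cdot,\cdot\rangle$, with $Z\alpha=x$ and $Z\beta=y$. The map $I+p^eZ$ is symplectic modulo $p^{e+1}$ and matches the pairs modulo $p^{e+1}$.

The reduction $\Sp_6\Z\to\Sp_6(\Z/m)$ is onto for every $m$. By induction on $e$ and the Chinese remainder theorem, the pairs are therefore matched modulo $L$ by some $g\in\Sp(H)$ with $g\equiv I \bmod 2$. Such a $g$ lies in $\Gamma$.
\end{proof}

\section{Splittings of small defect}\label{sec:small}

Call a triple of areas with sum $N$, or a splitting with these areas, {\em $\theta$-balanced} if each area is within $\theta N$ of the corresponding entry of $(N/5,2N/5,2N/5)$. The goal of this section is:

\begin{theorem}\label{small}
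Fix $\eps,\theta>0$ and an even integer $L$. Let $X\in\LL\setminus\DD$ be a primitive square-tiled surface of sufficiently large degree $N$, and let $P_X$ be the period map of an admissible marking. Then $X=X(P)$ for a $\theta$-balanced primitive splitting $P$ with
$$P\equiv P_X \bmod L\qquad\text{and}\qquad D(P)\le N^\eps.$$
\end{theorem}

\head{An auxiliary polynomial.}
Let $\xi=\xi(P)\in\R^{15}$ be the vector of the numbers $P(e)\times P(e')$, where $\{e,e'\}$ runs over pairs of basis vectors of $H$. It lies on the cone over the Grassmannian $\mathrm{Gr}(2,6)$. It satisfies $\xi(gP)=\det(g)\,\xi(P)$ for $g\in\GL$, and it is a primitive integer vector when $P$ is primitive.

For $g\in\Sp(H)$, the quantities $A_j$ and $s\times u_i$ of $P\circ g$ are integral linear forms in $\xi(P)$. Denote them by $A_j^g$ and $B_i^g$. We say that $g_1,\dots,g_K\in\Sp(H)$, with $K\ge15$, are in {\em general position} if, for each $j$, any $15$ of the forms $A_j^{g_n}$ are linearly independent.

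Such families exist for every $K$. Indeed, the forms $A_j^g$ correspond to bivectors $a\wedge b$ with $\langle a,b\rangle=1$, and these span $\bigwedge^2H_\Q$. Since $\Sp_6\Z$ is Zariski dense in the irreducible group $\Sp_6$, we can choose the $g_n$ one at a time, each outside finitely many proper subvarieties.

\begin{lemma}\label{aux}
There is an absolute constant $C$ such that the following holds. Given $g_1,\dots,g_K$ in general position, there are a constant $C'$ and a homogeneous polynomial $\Phi$, not identically zero on the cone, such that
$$\min_n D(P\circ g_n)\le C'\,|\xi(P)|^{C/\sqrt K}$$
whenever $P$ is primitive, all $P\circ g_n$ are splittings, and $\Phi(\xi(P))\neq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:ci}, $D(P\circ g)$ divides the product of the gcds of the seven pairs
$$(A_0^g,A_1^g),\quad (A_0^g,A_2^g),\quad (A_1^g,A_2^g),\quad (A_0^g,B_i^g),\quad (A_i^g,B_i^g)\qquad (i=1,2).$$

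Let $R$ be the homogeneous coordinate ring of $\mathrm{Gr}(2,6)$ over $\Q$. It is factorial, and $h(d)=\dim R_d$ is a polynomial of degree $8$. Two non-proportional linear forms are coprime in $R$. So the ideal that they generate has codimension
$$h(d)-2h(d-1)+h(d-2)=O\big(h(d)/d^2\big)$$
in $R_d$. For some $d=O(\sqrt K)$ there is thus a nonzero $\Phi\in R_d$ lying in the ideals of all $7K$ pairs. After clearing denominators, each of the $7K$ gcds divides the integer $\Phi(\xi)$.

Let $\Delta\ne0$ be the product of the determinants of all the $15$-tuples in the definition of general position. Fix one of the seven kinds of pair, and let $G_1,\dots,G_K$ be its gcds. If a prime power divides $15$ of the $G_n$, then it divides $15$ of the numbers $A_j^{g_n}(\xi)$, for one $j$. As $\xi$ is primitive, it then divides $\Delta$. Consequently $G_1\cdots G_K$ divides $\Phi(\xi)^{14}\Delta^K$.

Multiplying over the seven kinds gives $\prod_n D(P\circ g_n)=O(|\xi|^{98d})$. Taking $K$-th roots proves the lemma.
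\end{proof}

\head{Splittings in every congruence class.}
Let $\Sigma$ be the union of the $\GL$ orbits of the splittings in a small ball about $P_\circ$, all of them $\theta$-balanced. Their standard markings are admissible.

\begin{lemma}\label{classes}
For every $m\ge3$ there is a surface $X\in\LL$ on which every admissible marking is congruent modulo $m$ to the standard marking of some $P\in\Sigma$ with $X(P)=X$.
\end{lemma}

\begin{proof}
Let $\widetilde\LL$ be the connected cover of $\LL$ parametrizing admissible markings modulo $m$. Its deck group is the image $G$ of $\Gamma$ modulo $m$. For $(X,\mu)\in\widetilde\LL$, let $S(X,\mu)$ be the set of $g\in G$ such that $\mu\circ g$ is the reduction of a standard marking as in the statement.

Splittings persist under small deformations, so $S$ can only grow near a given point. The set $U_0\subset\LL$ where $|S|$ is maximal is therefore nonempty, open and $\GL$ invariant, and $S$ is nonempty and locally constant over it.

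By (a), the complement of $U_0$ is a finite union of proper affine invariant submanifolds, which have real codimension at least two. So the preimage of $U_0$ in $\widetilde\LL$ is connected, and $S$ is constant on it. Since $S(X,\mu\circ g)=g^{-1}S(X,\mu)$, we get $S=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Choose $K\ge15$ with $C/\sqrt K<\eps$, and choose $g_1,\dots,g_K$ in general position. Let $p$ be a prime dividing neither $L$ nor their determinant $\Delta$. Any family congruent to this one modulo $p$ is again in general position. Note that $\Gamma$ surjects onto $(\Gamma \bmod L)\times\Sp_6\F_p$.

Take the surface $X_0$ given by Lemma~\ref{classes} for $m=Lp$, with an admissible marking $\mu$. For each class $h\in\Gamma \bmod L$ we obtain $g_{h,1},\dots,g_{h,K}\in\Gamma$ in general position, all congruent to $h$ modulo $L$, such that each $\mu\circ g_{h,n}$ is the standard marking of a splitting in $\Sigma$. Let $\Phi_h$ be the polynomial that Lemma~\ref{aux} attaches to this family.

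These finitely many splittings persist near $X_0$. Choose a nonempty open set $V$ near $X_0$ on which no $\Phi_h(\xi)$ vanishes and $|\xi|$ is at most a constant times the area; here $\xi$ is computed with the marking $\mu$. All these properties are $\GL$ invariant.

By Proposition~\ref{prop:open}, $X$ lies in $\GL\cdot V$ once $N$ is large. Let $Q$ be its period map in the marking carried over from $\mu$. Then $|\xi(Q)|=O(N)$ and $P_X\equiv Q\circ h \bmod L$ for some $h$. By Lemma~\ref{aux}, one of the splittings $P=Q\circ g_{h,n}$ has $D(P)=O(N^{C/\sqrt K})$. For large $N$ this is at most $N^\eps$.
\end{proof}

\section{Transferring area}\label{sec:bridge}

To apply Theorem~\ref{resplit} with large $k$, we need $v_0,v_1,v_2$ to be short and nearly parallel. In this section we construct such splittings in a prescribed congruence class. From now on $\eps=1/100$, and {\em balanced} means $\frac1{100}$-balanced.

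A {\em template of level $M$} is an integral homomorphism $P^*$ for which each $v_j^*$ has content $e_j$ dividing $M^2$, and
$$|v_j^*-(0,1000M^4)|\le3M^4 .$$
Its vector $\delta$ has entries of size at most $10^7M^8$. An integer triple is {\em $M$-coprime} if every prime dividing two of its entries divides $M$. We will show:

\begin{theorem}\label{bridge}
Let $N$ be large, let $M\le N^{3\eps}$ be even, and let $P^*$ be a template of level $M$ with vector $\delta$. Let $A$ be an integer triple with sum $N$ that is congruent to the areas of $P^*$ modulo $M^3$. Suppose that $k\in\Z$ and that $A$ and $A+k\delta$ are both balanced and $M$-coprime.

Then there is an integral splitting $Q\equiv P^* \bmod M$ with areas $A$ such that $Q_k$ is a splitting with areas $A+k\delta$, $X(Q_k)=X(Q)$, and all prime factors of $D(Q)D(Q_k)$ divide $M$.
\end{theorem}

\head{Existence of templates.}

\begin{lemma}\label{template}
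Let $P$ be an integral splitting and let $M$ be a multiple of $D(P)$. There are two templates of level $M$, congruent to $P$ modulo $M$ and with the same areas as $P$, whose vectors $\delta$ are linearly independent.
\end{lemma}

\begin{proof}
Fix $j$ and write $(u_j,v_j)=c\,(u,v)$, where the four coordinates of $u,v$ are coprime. Then $c$ divides $D(P)$. We first choose $\lambda\in\Z$ so that the content of $v+M\lambda u$ divides $M$. At a given prime $p$ this fails for at most one class of $\lambda$ modulo $p$, and only if $p$ divides $u\times v$; so such a $\lambda$ exists. Replacing $v$ by $v+M\lambda u$, we may assume that the content $e_j$ of $v_j$ divides $M^2$.

Next choose a primitive vector $(x_j,y_j)\equiv v_j/e_j \bmod M$ with
$$1\le x_j\le M,\qquad |y_j-1000M^4/e_j|\le M^2 .$$
This is possible because, once $x_j$ is fixed, the allowed values of $y_j$ form a nonempty set of period $Mx_j$. Apply to $u_j$ and $v_j$ a matrix in $\SLZ$, congruent to $I$ modulo $M$, that takes $v_j/e_j$ to $(x_j,y_j)$. Doing this for $j=0,1,2$ gives a template.

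Replacing one $y_j$ by $y_j+Mx_j$ gives three more templates. With the $x_j$ fixed, $\delta$ is a linear function of $(y_0,y_1,y_2)$. It vanishes only when the three vectors are parallel, so it has rank two. Hence two of the four templates have independent $\delta$.
\end{proof}

\head{A sieve.}

\begin{lemma}\label{sieve}
Let $r\le6$, let $N$ be large, and let $R$ be an integer with $0<|R|\le N^{10}$. For each prime $p>r$ dividing $R$, forbid at most $r$ classes modulo $p$. Then some integer in $[0,N^\eps]$ avoids all the forbidden classes.
\end{lemma}

\begin{proof}
The number $w$ of primes involved is $O(\log N/\log\log N)$, so $(r+1)^w=N^{o(1)}$. By inclusion--exclusion, the number of allowed integers is at least $N^\eps(r+1)^{-w}-O((r+1)^w)$, which is positive.
\end{proof}

\begin{lemma}\label{line}
Let $N$ be large and let $A$ be a balanced $M$-coprime triple with sum $N$ whose pairwise gcds are at most $N^\eps$. Let $\delta\ne0$ be an integer triple with sum zero and entries of size at most $N^{1/2}$. Then there is an integer $R$ with $0<|R|\le N^5$ such that $A+k\delta$ is $M$-coprime as soon as $k$ avoids three suitable classes modulo each prime that divides $R$ but not $M$.
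\end{lemma}

\begin{proof}
Let $R=\prod_{i<j}(A_i\delta_j-A_j\delta_i)$. No pair $(\delta_i,\delta_j)$ is zero. If a factor of $R$ vanished, we would get $A_i\le\gcd(A_i,A_j)N^{1/2}$, contradicting that $A$ is balanced. So $R\neq0$.

Let $p\nmid M$. The pair $(A_i,A_j)$ is nonzero modulo $p$. So $p$ divides both $A_i+k\delta_i$ and $A_j+k\delta_j$ for at most one class of $k$, and only if $p\mid R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bridge}]
Put $v_j=v_j^*$. Since $e_j\mid M^2$, we can solve $u_j\times v_j=A_j$ with $u_j\equiv u_j^* \bmod M$. We may add to $s=u_0$ any multiple of $Mv_0/e_0$. So we can take
$$s=s_0+\sigma Mv_0/e_0,\qquad \sigma\in\Z\cap[0,N^\eps],$$
where the component of $s_0$ along $v_0$ has length at most $M|v_0|$. This defines $Q$, up to the choice of $\sigma$.

We have $|s|\le A_0/|v_0|+2N^\eps M|v_0|$. Also $|v_i-v_0|\le6M^4$ and $997M^4\le|v_0|\le1003M^4$. Therefore
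$$|s\times v_i-A_0|\le A_0/100+O(M^9N^\eps)=A_0/100+o(N).$$
Thus all three numbers $s\times v_j$ lie between $0.18N$ and $0.22N$, while $A_1,A_2\ge0.39N$ and $|k\delta_j|\le0.02N$. Theorem~\ref{resplit} applies and gives $X(Q_k)=X(Q)$.

It remains to choose $\sigma$. Let $p\nmid M$ be a prime. No $v_j$ vanishes modulo $p$, and $p$ divides at most one $A_j$.
\begin{itemize}
\item If $p$ divides no area, then $p\nmid D(Q)$.
\item If $p\mid A_0$, then $p\mid D(Q)$ only when $s\equiv0$. This excludes at most one class of $\sigma$.
\item If $p\mid A_i$ with $i\neq0$, then $p\mid D(Q)$ only when $s\times v_i\equiv0$. If $v_i$ is proportional to $v_0$ modulo $p$, this never happens, because $s\times v_0=A_0\not\equiv0$. Otherwise it excludes one class of $\sigma$.
\end{itemize}
The same argument applies to $Q_k$, with $s+k\gamma$ in place of $s$. So at most two classes are excluded modulo each $p\nmid M$ dividing the product of the six areas. These primes are odd, and Lemma~\ref{sieve} with $r=2$ provides $\sigma$.
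\end{proof}

\section{Proof of the main results}\label{sec:proof}

We carry out steps II and III of the introduction, and then deduce Theorems~\ref{main} and~\ref{classification}. Step II is:

\begin{theorem}\label{clean}
Fix a multiple $L$ of $210$. Let $P$ be a $\frac1{200}$-balanced primitive splitting of large degree $N$, with $D(P)\le N^\eps$. Then there is a splitting $P'\sim P$, congruent to $P$ modulo $L$, whose areas differ from those of $P$ by at most $6N^{1/2}$, and such that every prime factor of $D(P')$ divides $L$.
\end{theorem}

\head{Changes of basis.}
Let $\mathcal B\subset\Sp(H)$ be generated by $\mathrm{SL}(H_1)$, $\mathrm{SL}(H_2)$ and the map $b_0\mapsto b_0+2a_0$. For $\beta\in\mathcal B$, the splittings $P\circ\beta$ and $P$ have the same surface, the same areas and the same defect.

\begin{lemma}\label{modp}
Let $P$ be primitive, let $p$ be an odd prime dividing $A_j$, and let $V_j\subset\F_p^2$ be the image of $H_j$. There is $\beta\in\mathcal B$ such that, for every $k\not\equiv0 \bmod p$, the image of $H_j$ modulo $p$ under $(P\circ\beta)_k$ has larger dimension than $V_j$.
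\end{lemma}

\begin{proof}
We work modulo $p$. Through $\beta$ we can choose the three vectors $v_0,v_1,v_2$ independently. For $i=1,2$, the vector $v_i$ can be the image of any nonzero element of $H_i/pH_i$. The vector $v_0$ can be any point of $v_0+\F_ps$. If $V_j\ne0$, choose $v_j\ne0$.

We claim that the other two vectors can be chosen with sum outside $V_j$. This is clear if one of them takes more than one value modulo $V_j$. Suppose neither does. Since $v_i$ can be replaced by $-v_i$, both $V_1$ and $V_2$ lie in $V_j$. Also $s\in V_j$. As $P$ is onto, we must have $j\ne0$ and $v_0\notin V_j$, and the sum is congruent to $v_0$ modulo $V_j$.

Thus $\gamma\notin V_j$. If $V_j=0$, the new vector $u_j=k\gamma$ is nonzero. If $V_j$ is a line, the new area $k\,\gamma\times v_j$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{clean}]
Put $M=L\,D(P)^2\le N^{3\eps}$. Write $M=M_1M_2$, where $M_2$ is the largest divisor of $M$ prime to $L$. All prime factors of $M_2$ are at least $11$. We keep $M$ fixed and modify $P$ in six rounds. In each round $P$ stays in its $\sim$ class and in its class modulo $M_1$, the new defect divides the old one, and the areas move by at most $N^{1/2}$.

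{\em Choices modulo $M$.} Consider a prime $p\mid M_2$ dividing some area, and take the first such $A_j$. Choose $\beta$ modulo $p$ by Lemma~\ref{modp}. Then choose $k_0\not\equiv0 \bmod p$ such that, in passing from $P\circ\beta$ to $(P\circ\beta)_{k_0}$:
\begin{itemize}
\item the areas prime to $p$ remain prime to $p$; and
\item none of the five factors of $D$ increases its $p$-adic valuation.
\end{itemize}
The first condition excludes at most two classes. For the second, each factor of $D((P\circ\beta)_k)$ is the gcd of two integer polynomials in $k$ of degree at most one. Outside one class of $k$ modulo $p$, its valuation equals the least valuation of their coefficients, which is at most its valuation at $k=0$. In all we exclude at most $8<p$ classes, so $k_0$ exists.

If $p\mid M_2$ divides no area, take $k_0$ divisible by the $p$-part of $M$. Finally take $\beta\equiv I$ and $k_0\equiv0$ modulo $M_1$. These conditions can be met simultaneously, by the Chinese remainder theorem and the surjectivity of $\SLZ\to\mathrm{SL}_2(\Z/M)$.

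{\em The move.} Let $A$ be the areas of $P$. By Lemma~\ref{template} there is a template of level $M$, congruent to $P\circ\beta$, with areas $A$ and with $\delta\neq0$. By Lemmas~\ref{line} and~\ref{sieve} there is $k\equiv k_0 \bmod M$, with $0\le k\le2MN^\eps$, such that $A+k\delta$ is $M$-coprime. Moreover $|k\delta_j|=O(M^9N^\eps)\le N^{1/2}$.

Theorem~\ref{bridge} gives a splitting $Q$, and Theorem~\ref{rigid} gives $Q\sim P$. Hence $Q_k\sim P$; in particular $Q_k$ is primitive. We have $Q_k\equiv(P\circ\beta)_{k_0} \bmod M$, and all prime factors of $D(Q_k)$ divide $M$. By \eqref{eq:cong} and the choice of $k_0$, $D(Q_k)$ divides $D(P)$. We replace $P$ by $Q_k$, which ends the round.

For each $p\mid M_2$, two rounds suffice to make a given area prime to $p$, and it then stays so. After six rounds no prime factor of $M_2$ divides an area. So none of them divides the defect.
\end{proof}

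\head{Connecting the areas.}
We now fix the constants. With $D_0$ as in Theorem~\ref{reference}, put
$$m=210\,(D_0!)^2,\qquad C_1=10^7m^8,\qquad L=m^3\,(2C_1^2)!,\qquad \theta=10^{-4}C_1^{-2}.$$
Fix a type $\tau$ and a large $N$ of the corresponding parity. Call an integral splitting of degree $N$ {\em reduced} if it is congruent to $P^{\tau,N}$ modulo $m$ and all prime factors of its defect divide $m$. By \eqref{eq:cong} its defect is then $D(P^{\tau,N})$. So Theorem~\ref{rigid}, with $M=m$, shows:
\begin{equation}\label{eq:reduced}
\text{two reduced splittings with the same areas satisfy } P\sim P'.
\end{equation}

\begin{proposition}\label{connect}
Two reduced splittings $P,P'$ that are $2\theta$-balanced and congruent modulo $L$ satisfy $P\sim P'$.
\end{proposition}

\begin{proof}
Let $A,A'$ be their areas. Apply Lemma~\ref{template} to $P$ with $M=m$, and let $\delta,\delta'$ be the vectors of the two templates. Their entries have size at most $C_1$. So they span a sublattice of index at most $2C_1^2$ in the lattice of triples with sum zero. Since $A'\equiv A \bmod L$, we can write
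$$A'-A=x\delta+y\delta',\qquad x,y\in m^3\Z .$$
By Cramer's rule, the entries of $x\delta$ and $y\delta'$ have size at most $8C_1^2\theta N<N/1000$.

For a multiple $k$ of $m^3$ with $0\le k\le m^3N^\eps$, consider the path
$$A\ \longrightarrow\ B=A+k\delta\ \longrightarrow\ B'=B+y\delta'\ \longrightarrow\ A'=B'+(x-k)\delta .$$
All four triples are balanced and congruent to $A$ modulo $m^3$. Apply Lemma~\ref{line} to $B=A+k\delta$ and to $B'=A'+(k-x)\delta$. Then Lemma~\ref{sieve} with $r=6$ gives a $k$ for which both $B$ and $B'$ are $m$-coprime.

For each arrow, Theorem~\ref{bridge} gives two splittings of one surface, whose areas are the two ends of the arrow. Both are reduced, because $k$, $y$ and $x-k$ are multiples of $m$. By \eqref{eq:reduced} these three surfaces, together with $X(P)$ and $X(P')$, lie in one $\SLZ$ orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{prop:types} and Theorem~\ref{reference}(i), for large $N$ the types that occur in $\LL\setminus\DD$ are exactly those in \eqref{eq:types}, and they are $\SLZ$ invariant.

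Consider an $\SLZ$ orbit in $\LL\setminus\DD$ of large degree $N$ and type $\tau$. By Theorems~\ref{reference}(ii) and~\ref{small}, it contains a surface $X(P)$ where $P$ is $\theta$-balanced, $P\equiv P^{\tau,N} \bmod L$ and $D(P)\le N^\eps$.

Theorem~\ref{clean} replaces $P$ by a $2\theta$-balanced splitting, in the same orbit and the same class modulo $L$, whose defect has only prime factors dividing $L$. By \eqref{eq:cong} this defect equals $D(P^{\tau,N})$, so the splitting is reduced. By Proposition~\ref{connect}, any two orbits of degree $N$ and type $\tau$ therefore coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
By (d) and (c), all but finitely many non-arithmetic closed orbits in $\LL$ lie in $\DD$. A surface in $\DD$ has a closed orbit exactly when the surface that it covers does. This gives (2).

An arithmetic closed orbit contains a primitive square-tiled surface, which is unique up to $\SLZ$. Only finitely many such surfaces have degree less than $N_0$. By Theorem~\ref{main}, the remaining orbits outside $\DD$ correspond bijectively to the pairs $(N,\tau)$. Distinct orbits give distinct curves in $\M_2$, since a tangent vector to a Teichm\"uller disk determines its quadratic differential up to scale. This gives (1).
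\end{proof}

\end{document}
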